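\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{que}[prop]{Question}
\newtheorem{expl}[prop]{Example}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dv}{\operatorname{div}}
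\newcommand{\wt}{\mathrm{wt}}
\newcommand{\reg}{\mathrm{reg}}

\numberwithin{equation}{section}

\title[Boundedness of log canonical boundaries]{On boundedness of log canonical boundaries and minimal log discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a reduced log canonical boundary on an $n$-dimensional terminal singularity has at most $2^{n-1}$ branches, with no assumption on the local volume or the class group. We also show that a log canonical anti-canonical divisor on a terminal Fano $n$-fold has at most $2^{n+1}-2$ components, and that a reduced log canonical fiber of a terminal Fano fibration of dimension $n$ over a curve has at most $2^{n-1}$ components. All three bounds are sharp in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

The boundedness of klt singularities is now well understood as long as the local volume stays away from zero. Zhuang \cite{Zhu} proved that K-semistable log Fano cones are bounded once their local volumes are bounded from below and their minimal log discrepancies of Koll\'ar components are bounded from above. Xu and Zhuang \cite{XZ-bdd} then removed the second condition; see \cite{HLQ,Han} for later developments.

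Much less is known when only the discrepancies are controlled, as is typical in the minimal model program. For example, the threefold singularities
\begin{equation} \label{eq:cA}
(xy=z^r+w^r)\subseteq \bA^4\qquad (r\ge 2)
\end{equation}
are terminal, but their local volumes tend to zero and their local class groups have rank $r-1$. One would like to know what remains bounded in this situation. The recent preprint \cite{OAI} treats the log canonical threshold of the maximal ideal. Here we consider the size of a log canonical boundary.

Let $x\in X$ be an $n$-dimensional klt singularity. We say that a reduced divisor $B$ is an \emph{lc boundary at $x$} if $(X,B+B')$ is lc near $x$ for some effective $\bQ$-divisor $B'$. Let $b$ be the number of components of $B$ through $x$. If these components are $\bQ$-Cartier, then $b\le n$ by \cite[Theorem 18.22]{Kol92}. In general $b\le n+\rho$, where $\rho$ is the rank of the local class group. This is the local form of Shokurov's complexity inequality \cite{BMSZ,MS}. Our main result shows that for terminal singularities the class group can be eliminated.

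\begin{thm} \label{main:local}
Let $x\in X$ be an $n$-dimensional terminal singularity. Then every reduced lc boundary at $x$ has at most $2^{n-1}$ components through $x$.
\end{thm}

Since the hypotheses are preserved by \'etale base change, the same bound holds for the number of formal branches. Neither hypothesis can be dropped. Gorenstein toric threefold singularities are canonical and can have arbitrarily many invariant divisors, while the divisor $(x=0)$ on \eqref{eq:cA} has $r$ components.

Theorem \ref{main:local} is a case of a more precise relation with discrepancies. Consider the prime divisors $E$ over $X$ whose centers contain $x$ and lie in $\Sing X$. Let $\mu(x,X)$ be the infimum of their log discrepancies $A_X(E)$, and let $c(x,X)$ be the number of those with $A_X(E)\le 1$. For an isolated singular point, $\mu(x,X)$ is the minimal log discrepancy. For a terminal singularity we have $\mu(x,X)>1$ and $c(x,X)=0$.

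\begin{thm} \label{main:mld}
Let $x\in X$ be an $n$-dimensional klt singularity, and let $b$ be the number of components through $x$ of a reduced lc boundary at $x$.
\begin{enumerate}
\item If $\mu(x,X)>t$ for a positive integer $t$, then $\binom{b}{t}\le 2^{n-1}$.
\item If $\mu(x,X)>\frac{n+1}{2}$, then $b\le n$.
\item In general, $b\le 2^{n-1}\left\lfloor \frac{c(x,X)+3}{2}\right\rfloor$.
\end{enumerate}
\end{thm}

In fact, for any lower bound on $\mu(x,X)$, the optimal bound on $b$ is the one for Gorenstein toric singularities (Corollary \ref{cor:toric}).

We also obtain bounds for Fano varieties and their degenerations.

\begin{thm} \label{main:global}
Let $f\colon X\to Z$ be a projective contraction such that $X$ is terminal of dimension $n\ge 1$ and $-K_X$ is $f$-ample. Let $z\in Z$ be a closed point.
\begin{enumerate}
\item Let $(X,\Delta)$ be an lc pair with $K_X+\Delta\sim_\bQ 0$ over a neighbourhood of $z$. Then at most $2^{n+1}-2$ components of $\lfloor\Delta\rfloor$ meet $f^{-1}(z)$.
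\item If $Z$ is a curve and $(X,f^*z)$ is lc, then $f^*z$ has at most $2^{n-1}$ components.
\end{enumerate}
\end{thm}

When $Z$ is a point, the existence of some bound in (1) follows from Birkar's boundedness theorem \cite{Bir}, and the new content is the optimal value. For comparison, Casagrande \cite{Cas} proved the bound $3n$ for the invariant divisors on a $\bQ$-factorial Gorenstein toric Fano variety. In (2), if $X$ is smooth and the fiber has simple normal crossings, then there are at most $n$ components by \cite{Log}. Theorems \ref{main:local} and \ref{main:global} are sharp in every dimension, see Section \ref{ss:examples}.

We should be clear about the scope of these results. They concern only components of coefficient one (see Question \ref{que}). They do not settle the main open problems about singularities of small volume, namely the ACC and index conjectures for minimal log discrepancies.

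\subsection{Strategy of the proof}

For toric singularities, Theorem \ref{main:local} is a classical parity argument that goes back to Minkowski and Doignon \cite{Doi}. The invariant divisors are lattice points on an affine hyperplane in $\bZ^n$. If there are more than $2^{n-1}$ of them, then the midpoint of two of them is a lattice point. It gives an exceptional divisor of log discrepancy at most one.

A general singularity has no lattice, and the main point is to construct one. Let $D_1,\dots,D_b$ be the boundary components and let $\cX$ be the spectrum of their multi-section ring. It has dimension $n+b$ and carries an action of $\bT=\bG_m^b$, and each $D_j$ becomes a Cartier divisor on it. Log canonicity forces these $b$ divisors to be coordinate hyperplanes at the generic point of any component $\Gamma$ of their intersection. In particular $\dim\Gamma=n$, however large $b$ is. The weights of $\bT$ on $\Gamma$ therefore form a lattice of rank at most $n$, and its dual is the lattice we need. Monomial valuations along $\Gamma$ restrict to valuations on $X$, which play the role of the midpoints.

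Passing to a Cox ring to make the boundary Cartier is the idea behind \cite{BMSZ,MS}, and the singularities of Cox rings are studied in \cite{GOST,KO}. Closely related degenerations along several lc places appear in \cite{XZ-SDC}; see also \cite{BL}. What we add is the use of the generic stabilizer of $\Gamma$ to produce divisors of small discrepancy.

\subsection{Structure of the article}

Section \ref{s:prelim} contains three preliminary lemmas. We construct the lattice in Section \ref{ss:lattice}, prove the local and global theorems in Sections \ref{ss:local} and \ref{ss:global}, and discuss sharpness in Section \ref{ss:examples}.

\section{Preliminaries} \label{s:prelim}

\subsection{Notation and conventions}

The ground field $\bk$ is algebraically closed of characteristic zero. Boundaries have rational coefficients, and singularities of pairs are as in \cite{KM}. In particular, a klt or terminal variety is $\bQ$-Gorenstein, but need not be $\bQ$-factorial.

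A \emph{divisorial valuation} is a valuation $v=\lambda\cdot\ord_E$, where $\lambda\in\bQ_{>0}$ and $E$ is a prime divisor over the variety. Its center is regarded as a closed subvariety, and $A_X(v)=\lambda A_X(E)$. We call $v$ \emph{integral} if it takes values in $\bZ$. In this case $\lambda\in\bZ$, so $A_X(E)\le A_X(v)$. The restriction of a divisorial valuation to a subfield containing $\bk$ is divisorial or trivial.

For a nonzero rational $m$-canonical form $\theta$, we put
\[
a_v(\theta)=\lambda\cdot\left(1+\tfrac1m\ord_E\theta\right).
\]
For the trivial valuation we put $a_v(\theta)=A_X(v)=0$. If $K_X$ is $\bQ$-Cartier and $v$ has a center on $X$, then
\begin{equation} \label{eq:a}
a_v(\theta)=A_X(v)+\tfrac1m v(\dv\theta).
\end{equation}

\subsection{Invariant valuations}

When a torus acts on a pair, there is an equivariant log resolution. Thus the klt and lc conditions can be tested on invariant divisorial valuations. We use the following standard description of them.

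\begin{lem} \label{lem:invariant}
Let $K$ be the function field of a variety, and let $\bG_m^b$ act on $K(s_1,\dots,s_b)$ by rescaling the variables. Let $\nu$ be an invariant divisorial valuation and let $v=\nu|_K$. Then $\nu$ is determined by $v$ and the numbers $\nu(s_j)$. For any nonzero rational $m$-canonical form $\theta$ of $K$, we have
\[
a_\nu\Big(\theta\wedge\Big(\frac{ds_1}{s_1}\wedge\dots\wedge\frac{ds_b}{s_b}\Big)^{\otimes m}\Big)=a_v(\theta).
\]
\end{lem}

\begin{proof}
The valuation filtration on $K[s_1^{\pm1},\dots,s_b^{\pm1}]$ consists of invariant, hence graded, subspaces. Therefore
\[
\nu\Big(\sum_c f_cs^c\Big)=\min_c\Big\{v(f_c)+\sum_j c_j\nu(s_j)\Big\}.
\]
Choose a smooth model $Y$ of $K$ and a smooth prime divisor $E\subseteq Y$ such that $v$ is a multiple of $\ord_E$; take $E=0$ if $v$ is trivial. The formula shows that $\nu$ is a monomial valuation for the snc divisor on $Y\times(\bP^1)^b$ formed by the pullbacks of $E$ and of the toric boundary. After shrinking $Y$, the form in the statement is a generator of the sheaf of logarithmic $m$-canonical forms, multiplied by the $(m+\ord_E\theta)$-th power of an equation of $E$ if $E\neq0$. The equality follows.
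\end{proof}

\subsection{A smoothness criterion}

The next lemma is a variant of \cite[Theorem 18.22]{Kol92} at a point that need not be closed.

\begin{lem} \label{lem:smooth}
Let $(A,\fm)$ be a local ring of dimension $d\ge1$, essentially of finite type over $\bk$, such that $Y=\Spec A$ is klt. Let $\fa$ be an $\fm$-primary ideal and let $b\ge d$ be an integer. If $(Y,\fa^b)$ is lc, then $A$ is regular, $b=d$ and $\fa=\fm$.
\end{lem}

\begin{proof}
This is clear for $d=1$. Suppose that $d\ge2$. Let $H=\dv(g)$, where $g$ is a general $\bk$-linear combination of generators of $\fa$. On a log resolution of $(Y,\fa)$, the strict transform of $H$ is smooth and transversal to the exceptional locus, and $\ord_E(H)=\ord_E(\fa)$ for every exceptional divisor $E$. Hence $(Y,H;\fa^{b-1})$ is lc. Since $Y$ is klt and $b\ge2$, we also have $A_Y(E)>\ord_E(\fa)$ for all these $E$. Thus $(Y,H)$ is plt, and $H$ is normal by \cite[Proposition 5.51]{KM}.

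As $H$ is Cartier and normal, $Y$ is regular at the codimension one points of $H$, so the different vanishes. By adjunction, $H$ is klt and $(H,(\fa\cO_H)^{b-1})$ is lc. By induction on $d$, the ring $A/(g)$ is regular, $b-1=d-1$, and $\fa/(g)=\fm/(g)$. This proves the lemma.
\end{proof}

\subsection{Anti-canonical cones} \label{ss:cone}

Let $f\colon X\to Z$ be as in Theorem \ref{main:global}, with $Z$ affine. Fix a nonzero rational $n$-form $\theta$ and take $K_X=\dv\theta$. The anti-canonical cone is the normal affine variety
\[
C=\Spec\bigoplus_{m\ge0}H^0(X,-mK_X)\,t^m
\]
of dimension $n+1$. It contains $Z$ as the vertex section, and $C\setminus Z\to X$ is a Seifert $\bG_m$-bundle. A prime divisor $P\subseteq X$ gives a prime divisor $C(P)\subseteq C$, which contains the points of $f(P)\subseteq Z$. We write $\wt$ for the invariant valuation that is trivial on $K(X)$ and has $\wt(t)=1$.

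For a $\bG_m$-invariant divisorial valuation $\nu$ with center on $C$, the restriction $v=\nu|_{K(X)}$ has a center on $Z$, and hence on $X$. We put $\sigma(\nu)=\nu(t)+v(K_X)$.

\begin{lem} \label{lem:cone}
We have $K_C\sim0$. For every $\nu$ as above, $\sigma(\nu)\ge0$ and
\[
A_C(\nu)=A_X(v)+\sigma(\nu).
\]
In particular $C$ is klt. If $\nu$ is integral and $A_C(\nu)=1$, then either $\nu=\wt$ or $\nu=\ord_{C(P)}$ for a prime divisor $P\subseteq X$.
\end{lem}

\begin{proof}
Locally on $X_\reg$, write $\theta=g\theta_0$, where $\theta_0$ generates $\omega_X$. Then $\tau=gt$ is a fiber coordinate and $\theta\wedge dt=\theta_0\wedge d\tau$. So this form has no zeros or poles on the $\bG_m$-bundle over $X_\reg$. The only other possible divisor on $C$ is the vertex section, when $f$ is birational, and the same computation applies at its generic point. Hence $\theta\wedge dt$ generates $\omega_C$. By Lemma \ref{lem:invariant} and \eqref{eq:a},
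\[
A_C(\nu)=a_\nu(\theta\wedge dt)=a_v(\theta)+\nu(t)=A_X(v)+\sigma(\nu).
\]

For sufficiently divisible $m$ the divisor $-mK_X$ is globally generated. Thus there is some $g\in H^0(X,-mK_X)$ with $v(g)=m\,v(K_X)$, and $m\sigma(\nu)=\nu(gt^m)\ge0$.

If $v$ is trivial, then $\nu$ is a positive multiple of $\wt$, and $A_C(\wt)=1$. Otherwise $A_X(v)>0$. Hence $C$ is klt. Finally, suppose that $\nu$ is integral, $A_C(\nu)=1$ and $v$ is nontrivial. Then $v$ is integral and $A_X(v)\le1$. Since $X$ is terminal, $v=\ord_P$ for a prime divisor $P\subseteq X$, and $\sigma(\nu)=0$. This means that $\nu=\ord_{C(P)}$.
\end{proof}

\section{Boundedness}

\subsection{The lattice of a boundary} \label{ss:lattice}

Throughout this subsection, $X=\Spec R$ is an affine klt variety of dimension $n$ with $K_X\sim_\bQ0$, and $x\in X$ is a closed point. We fix distinct prime divisors $D_1,\dots,D_b$ through $x$, where $b\ge 1$. We assume that there are a nonzero $h\in R$ and an integer $r>0$ such that
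\begin{equation} \label{eq:setup}
\big(X,\tfrac1r\dv h\big)\ \text{is lc},\qquad \ord_{D_j}h=r\quad(1\le j\le b).
\end{equation}
Any reduced lc boundary at a klt point can be put in this form by shrinking $X$, since $B+B'$ is $\bQ$-Cartier. We write $e_1,\dots,e_b$ for the standard basis of $\bZ^b$.

\begin{prop} \label{prop:lattice}
There are a lattice $N$ of rank at most $n$, elements $u_1,\dots,u_b\in N$, and divisorial valuations $v_\xi$ indexed by $\xi\in\bQ^b_{\ge0}\setminus\{0\}$, with the following properties. Write $u(\xi)=\sum\xi_ju_j\in N_\bQ$.
\begin{enumerate}
\item $v_{e_j}=\ord_{D_j}$. The center of $v_\xi$ on $X$ contains $x$. It is contained in the center of $v_{\xi'}$ whenever the support of $\xi'$ is contained in that of $\xi$.
\item $A_X(v_\xi)=\sum\xi_j$.
\item $v_\xi=v_{\xi'}$ if and only if $u(\xi)=u(\xi')$.
\item If $u(\xi)\in N$, then $v_\xi$ is integral.
\item If the center of $v_\xi$ is not contained in $\Sing X$, then $\xi_j=v_\xi(f_j)$ for all $j$, where $f_j$ is an equation of $D_j$ at the generic point of the center.
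\item If $h$ is divisible in $R$ by some $g\in\fm_x$ that does not vanish along any $D_j$, then $\rk N\le n-1$.
\item If $\bG_m$ acts on $X$ and preserves every $D_j$, then every $v_\xi$ is $\bG_m$-invariant.
\end{enumerate}
\end{prop}

The construction uses the $\bZ^b$-graded ring
\[
\cR=\bigoplus_{c\in\bZ^b}H^0\Big(X,\cO_X\big(-\sum c_jD_j\big)\Big)\,s^{-c}\ \subseteq\ K(X)[s_1^{\pm1},\dots,s_b^{\pm1}].
\]
It is finitely generated by \cite[Corollary 1.1.9]{BCHM}, applied to a small $\bQ$-factorialization of $X$. It contains $s_1,\dots,s_b$, and its degree zero part is $R$. Let $\cX=\Spec\cR$, with its action of $\bT=\bG_m^b$ and its projection $\pi\colon\cX\to X$.

\begin{lem} \label{lem:cox}
The variety $\cX$ is klt, and $\pi^{-1}(\Sing X)$ has codimension at least two. If $\nu$ is a $\bT$-invariant divisorial valuation with center on $\cX$ and $v=\nu|_{K(X)}$, then $v$ is divisorial and
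\begin{equation} \label{eq:cox}
A_\cX(\nu)=A_X(v)\ge\tfrac1r v(h)\ge\sum_j\nu(s_j).
\end{equation}
In particular, $(\cX,\sum\dv s_j)$ is lc.
\end{lem}

\begin{proof}
Over an affine open set $U\subseteq X$ on which $D_j=\dv f_j$ for all $j$, the ring $\cR$ becomes
\begin{equation} \label{eq:torsor}
\cO(U)\big[(f_1s_1^{-1})^{\pm1},\dots,(f_bs_b^{-1})^{\pm1}\big].
\end{equation}
Thus $\pi$ is a $\bT$-torsor over $X_\reg$. For a prime divisor $P\subseteq X$, let $\nu_P$ be the order of vanishing along $\pi^{-1}(P\cap X_\reg)$. By definition, $\cR$ is the subring of $K(X)[s_1^{\pm1},\dots,s_b^{\pm1}]$ cut out by the conditions $\nu_P\ge0$. Hence $\cR$ is a Krull domain, and each of its essential valuations is either some $\nu_P$ or trivial on $K(X)$. It follows that $\cX$ is normal and that every prime divisor on $\cX$ meets $\pi^{-1}(X_\reg)$.

Let $\theta$ generate $\cO_X(mK_X)$ for some $m>0$. The form in Lemma \ref{lem:invariant} has no zeros or poles on $\pi^{-1}(X_\reg)$, so it generates $\cO_\cX(mK_\cX)$. The valuation $v$ has a center on $X$ because $R\subseteq\cR$. Lemma \ref{lem:invariant} now gives $A_\cX(\nu)=A_X(v)$.

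Since $X$ is affine, every graded piece of $\cR$ is nonzero. If $v$ were trivial, we would get $\nu(s^{-c})\ge0$ for all $c\in\bZ^b$, and $\nu$ would be trivial. So $v$ is divisorial and $A_X(v)>0$, which shows that $\cX$ is klt. The first inequality in \eqref{eq:cox} holds by \eqref{eq:setup}, and the second holds because $h\cdot(s_1\cdots s_b)^{-r}\in\cR$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lattice}]
We first construct $N$ and $v_\xi$. Let $\fa=(s_1,\dots,s_b)\subseteq\cR$. The degree zero part of $\fa$ is the sum of the ideals of the $D_j$, which lies in $\fm_x$. Hence $\fa+\fm_x\cR$ is a proper ideal, and we can choose an irreducible component $\Gamma$ of $V(\fa)$ that meets $\pi^{-1}(x)$. It is $\bT$-invariant because $\bT$ is connected. Let $\eta$ be its generic point.

By Krull's height theorem, $1\le\dim\cO_{\cX,\eta}\le b$. Since $s_1\cdots s_b\in\fa^b$, Lemma \ref{lem:cox} shows that $(\cX,\fa^b)$ is lc. By Lemma \ref{lem:smooth}, the ring $\cO_{\cX,\eta}$ is regular and $s_1,\dots,s_b$ is a regular system of parameters. As $\dim\cX=n+b$, we obtain $\dim\Gamma=n$.

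Let $M\subseteq\bZ^b$ be the group of those $c$ for which $\bk(\Gamma)$ contains a nonzero $\bT$-eigenfunction of the same weight as $s^{-c}$. Every rational eigenfunction on the affine variety $\Gamma$ is a quotient of regular ones. Thus $M$ is generated by those $c$ for which some element $fs^{-c}\in\cR$ does not vanish along $\Gamma$. The rank of $M$ is the dimension of a general $\bT$-orbit in $\Gamma$, so it is at most $n$. Put $N=\mathrm{Hom}(M,\bZ)$ and let $u_j\in N$ be the $j$-th coordinate function. Then $u(\xi)$ is the restriction of $\langle\,\cdot\,,\xi\rangle$ to $M$.

Let $\nu_\xi$ be the monomial valuation of $\cO_{\cX,\eta}$ with $\nu_\xi(s_j)=\xi_j$, see \cite[Section 3.1]{JM}. It is divisorial since $\xi$ is rational. It is $\bT$-invariant since $\bT$ preserves $\Gamma$ and rescales the $s_j$. We define
\[
v_\xi=\nu_\xi|_{K(X)},
\]
which is divisorial by Lemma \ref{lem:cox}.

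We now check the listed properties. The center of $\nu_\xi$ is the component of $\bigcap_{\xi_j>0}\dv s_j$ that contains $\Gamma$. This gives the assertions about centers in (1). By \eqref{eq:torsor} and Lemma \ref{lem:cox}, the divisor $\dv s_j$ is the closure of $\pi^{-1}(D_j\cap X_\reg)$, so $v_{e_j}=\ord_{D_j}$. Since $\cX$ is smooth at $\eta$, we have $A_\cX(\nu_\xi)=\sum\xi_j$, and (2) follows from \eqref{eq:cox}.

For (3) and (4), let $0\ne f\in R$. Expand $f=\sum_c\alpha_cs^c$ in the completion of $\cO_{\cX,\eta}$, where each $\alpha_c$ is zero or a unit of $\cO_{\cX,\eta}$. Let $V(f)\subseteq\bZ^b_{\ge0}$ be the finite set of vertices of the Newton polyhedron $\mathrm{conv}\{c\mid\alpha_c\ne0\}+\bR^b_{\ge0}$. Then
\begin{equation} \label{eq:newton}
v_\xi(f)=\min_{c\in V(f)}\langle c,\xi\rangle\qquad\text{for all }\xi.
\end{equation}
We claim that $V(f)\subseteq M$. Given $c\in V(f)$, choose $\zeta\in\bQ^b_{>0}$ such that $\langle\,\cdot\,,\zeta\rangle$ attains its minimum on the Newton polyhedron only at $c$. Then $\nu_\zeta(fs^{-c}-\alpha_c)>0$. The center of $\nu_\zeta$ is $\Gamma$, so the residue field of $\nu_\zeta$ contains $\bk(\Gamma)$, compatibly with the action of $\bT$. In this residue field, the class of $fs^{-c}$ equals $\alpha_c|_\Gamma\in\bk(\Gamma)^*$. As $f$ is $\bT$-invariant, $\alpha_c|_\Gamma$ is an eigenfunction of the same weight as $s^{-c}$. This proves the claim.

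By the claim and \eqref{eq:newton}, the valuation $v_\xi$ depends only on $u(\xi)$, and it is integral if $u(\xi)\in N$. Conversely, if $fs^{-c}\in\cR$ does not vanish along $\Gamma$, then it is a unit at $\eta$, so $v_\xi(f)=\langle c,\xi\rangle$. Since these $c$ generate $M$, the valuation $v_\xi$ determines $u(\xi)$. This proves (3) and (4).

In the situation of (5), the generic point of the center of $\nu_\xi$ lies over $X_\reg$. By \eqref{eq:torsor}, the function $f_js_j^{-1}$ is a unit there. Hence $v_\xi(f_j)=\nu_\xi(s_j)=\xi_j$.

In the situation of (6), we have $hg^{-1}(s_1\cdots s_b)^{-r}\in\cR$. For $\xi=(1,\dots,1)$ this gives
\[
b=A_X(v_\xi)\ge\tfrac1rv_\xi(h)\ge b+\tfrac1rv_\xi(g).
\]
So $g$ does not vanish along $\Gamma$. It does vanish on the nonempty set $\Gamma\cap\pi^{-1}(x)$. Therefore $g|_\Gamma$ is a nonconstant $\bT$-invariant function, and the $\bT$-orbits in $\Gamma$ have dimension at most $n-1$.

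Finally, an action as in (7) lifts to an action on $\cX$ that fixes each function $s_j$. It preserves $\Gamma$ by connectedness, and hence preserves $\nu_\xi$.
\end{proof}

We record two consequences for later use. First, by (1), (2), (4) and (5):
\begin{equation} \label{eq:fractional}
\parbox{0.82\textwidth}{if $u(\xi)\in N$ and $\xi\notin\bZ^b$, then $v_\xi$ is an integer multiple of $\ord_E$, where $A_X(E)\le\sum\xi_j$ and the center of $E$ contains $x$ and lies in $\Sing X$.}
\end{equation}

Second, the $u_j$ are distinct and lie on an affine hyperplane that avoids the origin. They are distinct by (1) and (3). Suppose that $\sum a_ju_j=0$ for some $a\in\bZ^b$, and choose $\xi$ such that both $\xi$ and $\xi+a$ have positive entries. Then $v_\xi=v_{\xi+a}$ by (3), so $\sum a_j=0$ by (2). Consequently, the lattice $N_0\subseteq N$ generated by the differences $u_i-u_j$ satisfies
\begin{equation} \label{eq:rank}
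\rk N_0\le\rk N-1.
\end{equation}

\subsection{Proofs of the local results} \label{ss:local}

Theorem \ref{main:local} is the case $t=1$ of Theorem \ref{main:mld}(1).

\begin{proof}[Proof of Theorem \ref{main:mld}]
We may assume that $b\ge1$ and that we are in the setting of Section \ref{ss:lattice}. For $I\subseteq\{1,\dots,b\}$, put $e_I=\sum_{j\in I}e_j$.

(1) If $|I|=t$, then $u(e_I)\in tu_1+N_0$. By \eqref{eq:rank}, this coset has at most $2^{n-1}$ classes modulo $2N_0$. If $\binom bt>2^{n-1}$, there are distinct subsets $I,J$ of size $t$ with $u(e_I)-u(e_J)\in2N_0$. Let $\xi=\frac12(e_{I\setminus J}+e_{J\setminus I})$. Then $\xi\notin\bZ^b$, $\sum\xi_j\le t$, and
\[
u(\xi)=\tfrac12\big(u(e_I)-u(e_J)\big)+u(e_{J\setminus I})\in N.
\]
By \eqref{eq:fractional} we get $\mu(x,X)\le t$.

(2) If $b\ge n+1$, then $u_1,\dots,u_{n+1}$ are linearly dependent in $N/2N$. So $u(\frac12e_I)\in N$ for some nonempty $I$ with $|I|\le n+1$. By \eqref{eq:fractional} we get $\mu(x,X)\le\frac{n+1}2$.

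(3) Suppose that $m\ge2$ of the $u_j$ are congruent modulo $2N_0$. Label them $u_1,\dots,u_m$ so that a general linear function is increasing on them. Then the midpoints of the $2m-3$ pairs
\[
(u_1,u_2),\dots,(u_1,u_m),(u_2,u_m),\dots,(u_{m-1},u_m)
\]
are distinct points of $N$. By Proposition \ref{prop:lattice}(2) and (3), they give distinct valuations of log discrepancy one, so no two of these valuations are proportional. By \eqref{eq:fractional} we get $2m-3\le c(x,X)$. There are at most $2^{n-1}$ congruence classes, and the bound follows.
\end{proof}

\begin{cor} \label{cor:toric}
In the setting of Theorem \ref{main:mld}, suppose that $b\ge1$. Then there is an affine Gorenstein toric variety $X'$ of dimension at most $n$, with a fixed point $x'$ and exactly $b$ invariant prime divisors, such that $\mu(x',X')\ge\mu(x,X)$.
\end{cor}

\begin{proof}
Let $X'$ be given by the cone spanned by the $u_j$ in the lattice $N'\subseteq N$ that they generate. There is a homomorphism $N'\to\bZ$ sending each $u_j$ to $1$. Every $u_j$ spans an extremal ray: otherwise $\ord_{D_j}=v_\xi$ for some $\xi$ with $\xi_j=0$, and $D_j$ would lie in another $D_i$ by Proposition \ref{prop:lattice}(1). So $X'$ is Gorenstein, with a fixed point and $b$ invariant prime divisors.

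The number $\mu(x',X')$ is computed by toric divisors. Such a divisor corresponds to a point $u(\xi)\in N'$ in the relative interior of a singular face $\tau$, and its log discrepancy is $\sum\xi_j=A_X(v_\xi)$. Since $v_\xi$ is integral, it suffices to show that its center lies in $\Sing X$.

Suppose not. By Proposition \ref{prop:lattice}(3) and (5), the vector $\xi$ is then uniquely determined by $u(\xi)$. Hence $\tau$ is simplicial, and the support of $\xi$ is the set of its rays. As $\tau$ is singular, it contains a point $u(\xi')\in N'$ with $\xi'\notin\bZ^b$. The center of $v_{\xi'}$ lies in $\Sing X$ by \eqref{eq:fractional}, and it contains the center of $v_\xi$ by Proposition \ref{prop:lattice}(1). This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main:global}} \label{ss:global}

\begin{proof}
(1) Let $D_1,\dots,D_b$ be the components in question, where we may assume that $b\ge 1$. After shrinking $Z$, we may assume that $Z$ is affine and that $r\Delta=\dv(g)-rK_X$ for some $r>0$ and $g\in H^0(X,-rK_X)$. Let $C$ be the cone from Section \ref{ss:cone}, let $x\in C$ be the point $z$ of the vertex section, and let $h=gt^r$. In the notation of Lemma \ref{lem:cone}, we have $\frac1r\nu(h)=v(\Delta)+\sigma(\nu)$. Therefore
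\[
A_C(\nu)-\tfrac1r\nu(h)=A_X(v)-v(\Delta)\ge0.
\]
Thus $C$, $h$ and the divisors $C(D_j)\ni x$ satisfy \eqref{eq:setup}. We apply Proposition \ref{prop:lattice} in dimension $n+1$. By \eqref{eq:rank}, the coset $u_1+N_0$ has at most $2^n$ classes modulo $2N_0$.

We claim:
\begin{equation} \label{eq:wt}
\parbox{0.82\textwidth}{if $u(\xi)\in N$, $\sum\xi_j=1$, and $\xi$ has at least two nonzero entries, then $v_\xi=\wt$.}
\end{equation}
Indeed, by Proposition \ref{prop:lattice}(2), (4) and (7), the valuation $v_\xi$ is integral and invariant, and has log discrepancy one. By Proposition \ref{prop:lattice}(1), its center lies in two distinct prime divisors, so the center is not a divisor. The claim follows from Lemma \ref{lem:cone}.

If no two of the $u_j$ are congruent modulo $2N_0$, then $b\le2^n\le2^{n+1}-2$. So suppose that $u_1\equiv u_2$, and let $o=\frac12(u_1+u_2)\in u_1+N_0$. By \eqref{eq:wt} and Proposition \ref{prop:lattice}(3), every congruent pair $u_i\neq u_j$ has midpoint $o$. Since the $u_j$ are distinct, each class contains at most two of them.

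Moreover, the class of $o$ contains none of them. For if $u_k\equiv o$, then \eqref{eq:wt} applies to $\xi=\frac12e_k+\frac14(e_1+e_2)$ and gives $\frac12(u_k+o)=o$. Then $u_k=o$ and $\ord_{C(D_k)}=\wt$, which is absurd. Hence $b\le2(2^n-1)$.

(2) The fiber is reduced because $(X,f^*z)$ is lc; write $f^*z=D_1+\dots+D_b$. Shrink $Z$ so that it is affine and $z=\dv(p)$ for a regular function $p$. Choose $r$ such that $-rK_X$ is very ample, and let $G$ be the divisor of a general section $g_0\in H^0(X,-rK_X)$. Then $\Delta=f^*z+\frac1rG$ satisfies the assumptions of (1), with $h=p^r\cdot g_0t^r$.

The factor $g_0t^r$ vanishes at $x$ and does not vanish along any $C(D_j)$. By Proposition \ref{prop:lattice}(6) and \eqref{eq:rank}, we have $\rk N_0\le n-1$. The center of each $v_\xi$ lies in some $C(D_j)$, so $v_\xi(p)>0$ and $v_\xi\ne\wt$. By \eqref{eq:wt}, no two of the $u_j$ are congruent modulo $2N_0$. Hence $b\le2^{n-1}$.
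\end{proof}

\subsection{Examples} \label{ss:examples}

The bounds are clearly attained when $n=1$, so let $n\ge2$.

\begin{expl} \label{ex:cube}
Let $X=(x_1y_1=\dots=x_{n-1}y_{n-1})\subseteq\bA^{2n-2}$. This is the Gorenstein toric variety given by the cone over $[0,1]^{n-1}\times\{1\}$. It is terminal because the only lattice points of the cube are its vertices. Its toric boundary is lc and has $2^{n-1}$ components through the origin. So Theorem \ref{main:local} is sharp.
\end{expl}

\begin{expl}
Let $P$ be the image of $[0,1]^{n+1}$ in $\bR^{n+1}/\bR(1,\dots,1)$, with the lattice given by the image of $\bZ^{n+1}$. It is defined by the inequality $\max_ix_i-\min_ix_i\le1$. Its lattice points are the origin and the images of the $2^{n+1}-2$ nonconstant vectors in $\{0,1\}^{n+1}$, and each of the latter is a vertex. The fan over the faces of $P$ therefore defines a terminal toric Fano $n$-fold with $2^{n+1}-2$ invariant prime divisors. So Theorem \ref{main:global}(1) is sharp.
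\end{expl}

\begin{expl}
Let $S\to\bA^1$ be the blowup of $\bP^1\times\bA^1$ at a point over $0$, and let $f\colon X\to\bA^1$ be the fiber product of $n-1$ copies of $S$. Then $-K_X$ is $f$-ample. Each singularity of $X$ is the product of a smooth germ and a singularity as in Example \ref{ex:cube}, so $X$ is terminal. The pair $(X,f^*0)$ is toric with reduced boundary, hence lc, and $f^*0$ has $2^{n-1}$ components. So Theorem \ref{main:global}(2) is sharp.
\end{expl}

\begin{expl}
For $m\ge2$, the affine cone over the Segre embedding of $\bP^{m-1}\times\bP^{m-1}$ is an isolated toric singularity of dimension $n=2m-1$. Its minimal log discrepancy is $m=\frac{n+1}2$, and it has $n+1$ invariant prime divisors. So the threshold in Theorem \ref{main:mld}(2) is sharp for odd $n\ge 3$.
\end{expl}

Our argument needs coefficient one in order to apply Lemma \ref{lem:smooth}. We do not know the answer to the following.

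\begin{que} \label{que}
Let $x\in X$ be an $n$-dimensional terminal singularity, and let $(X,\sum a_jD_j)$ be an lc pair with every $D_j$ passing through $x$. Is $\sum a_j\le2^{n-1}$?
\end{que}

\begin{thebibliography}{BCHM10}

\bibitem[Bir21]{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) \textbf{193} (2021).

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BL26]{BL} H.~Blum and Y.~Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.

\bibitem[BMSZ18]{BMSZ} M.~Brown, J.~McKernan, R.~Svaldi and H.~R.~Zong, \emph{A geometric characterization of toric varieties}, Duke Math. J. \textbf{167} (2018).

\bibitem[Cas06]{Cas} C.~Casagrande, \emph{The number of vertices of a Fano polytope}, Ann. Inst. Fourier \textbf{56} (2006).

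\bibitem[Doi73]{Doi} J.-P.~Doignon, \emph{Convexity in cristallographical lattices}, J. Geom. \textbf{3} (1973).

\bibitem[GOST15]{GOST} Y.~Gongyo, S.~Okawa, A.~Sannai and S.~Takagi, \emph{Characterization of varieties of Fano type via singularities of Cox rings}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem[Han26]{Han} J.~Han, \emph{A sharp inequality between local volumes and minimal log discrepancies}, arXiv:2608.16726.

\bibitem[HLQ24]{HLQ} J.~Han, J.~Liu and L.~Qi, \emph{ACC for local volumes}, preprint (2024).

\bibitem[JM12]{JM} M.~Jonsson and M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[KO15]{KO} Y.~Kawamata and S.~Okawa, \emph{Mori dream spaces of Calabi--Yau type and log canonicity of Cox rings}, J. Reine Angew. Math. \textbf{701} (2015).

\bibitem[Kol92]{Kol92} J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

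\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, 1998.

\bibitem[Log22]{Log} K.~Loginov, \emph{On semistable degenerations of Fano varieties}, Eur. J. Math. \textbf{8} (2022).

\bibitem[MS21]{MS} J.~Moraga and R.~Svaldi, \emph{A geometric characterization of toric singularities}, preprint (2021).

\bibitem[OAI26]{OAI} OpenAI, \emph{Uniform Cartier sections for Fano type contractions}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem[XZ24]{XZ-bdd} C.~Xu and Z.~Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, preprint (2024).

\bibitem[XZ25]{XZ-SDC} C.~Xu and Z.~Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem[Zhu24]{Zhu} Z.~Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components, II}, Geom. Topol. \textbf{28} (2024).

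\end{thebibliography}

\end{document}
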